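\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\d}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\kk}{\mathsf k}
\newcommand{\rr}{\mathsf r}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\let\e\varepsilon

\begin{document}

\title[The law of mass action in Kramers' limit]{From Diffusion to Reaction for Interacting Atoms: The Law of Mass Action in Kramers' Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

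\begin{abstract}
We consider many Brownian atoms in dimension $d\ge3$ that interact through a smooth potential of finite range. The model prescribes no reactions: its law solves a linear Fokker--Planck equation, which is a Wasserstein gradient flow. Molecules are deep wells of the potential.

We prove that, in a joint limit of low temperature and low density, the concentrations of the molecules converge to the solution of a nonlinear reaction-diffusion system of mass-action type. The result holds for arbitrary times and arbitrary bounded initial concentrations, with an algebraic rate. The species, the reactions and the rate constants are all determined by the potential. We assume that stable molecules have bounded size, and that the number of collisions per molecule grows at most like a small power of the size of the system. For a pair potential we obtain $\sA+\sB\rightleftharpoons\sA\sB$ with explicit Kramers constants.

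The main step is an a priori bound on the concentration of atoms at all scales, which rests on the equality of action and reaction. It reduces the dynamics over short time intervals to problems involving one or two molecules, and it makes the resulting time-stepping scheme stable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kramers~\cite{Kra40} proposed to view a chemical reaction as the escape of a Brownian particle from a potential well. In this picture reaction is a limiting form of diffusion. Peletier, Savar\'e and Veneroni~\cite{PSV10} made the limit rigorous, and Arnrich, Mielke, Peletier, Savar\'e and Veneroni~\cite{AMPSV12} and Herrmann and Niethammer~\cite{HN11} carried it out within the Wasserstein gradient-flow structure. Since there is a single particle, the outcome is the linear reaction $\sA\rightleftharpoons\sB$.

Most of chemistry concerns molecules that meet, exchange atoms and break up, and is described by the nonlinear law of mass action. It is pointed out in~\cite{AMPSV12} that such systems have gradient structures compatible with that of diffusion~\cite{Mie11}. This suggests the question that we study here: \emph{Is the law of mass action also a limit of pure diffusion?}

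There are many derivations of nonlinear reaction-diffusion equations from particle systems, and we review them in Section~\ref{sec:comparison}. They start from a list of species and from rules by which particles are created and destroyed. In Kramers' picture there are only atoms and forces. One has to show that the atoms stay organized in molecules, that their encounters are described by rate constants, and that large aggregates do not build up, all over times that are exponentially long in the inverse temperature. We prove this for a general class of potentials.

\subsection{Kramers' problem for many atoms}

Let $d\ge3$. Each atom has a \emph{type}, taken from a finite set. An \emph{interaction} is a function $V(x)=\sum_I V_I(x_I)$ of the positions $x=(x_i)$, where $I$ runs over sets of at least two and at most a fixed number of atoms. Each $V_I$ is smooth, is invariant under translations and under relabellings that preserve types, and vanishes if $x_I$ has diameter at least~$1$. We fix two interactions $V$ and $V_1$ (one may take $V_1=0$) and consider
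\begin{equation}\label{eq:sde}
\d x_i=-\nabla_iU(x)\,\d t+\sqrt2\,\d B_i,\qquad U=\frac V\e+V_1,
\end{equation}
on the torus $(\R/L\mathbb Z)^d$. Here $\e>0$ is the temperature, and the $B_i$ are independent Brownian motions for a filtration $(\cF_t)$ satisfying the usual conditions. The law of $x$ solves $\partial_t\rho=\operatorname{div}(\nabla\rho+\rho\nabla U)$, the Wasserstein gradient flow of the free energy. This is the equation of~\cite{AMPSV12}, posed on the configuration space of all atoms.

\subsection{Molecules}

A \emph{shape} is a configuration of finitely many atoms in $\R^d$, modulo translations. Our assumption on $V$ involves an activation energy $H>0$, a maximal molecular size $q\ge2$, and two constants $n_*$ and $\theta$ that will depend only on $d$ and $q$. For each set of at most $q$ atoms we are given a finite, possibly empty, family of sets of shapes, called \emph{wells}. These families are invariant under relabelling. The unique shape of a single atom counts as a well.
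\begin{itemize}
\item[(V1)] Each well $W$ is a connected component of $\{V<V(z)+H\}$, where $z\in W$ is a fixed minimizer of $V$ over $W$, called its \emph{bottom}. All shapes in $W$ have diameter less than~$1$.
\item[(V2)] Each shape $x$ of at most $n_*$ atoms can be joined, within $\{V<V(x)+\theta H\}$, to the bottom of a well or to shapes of arbitrarily large diameter.
\end{itemize}
Thus every trap of the landscape is either deep or shallow, and deep traps contain at most $q$ atoms. Minima and saddle points may be degenerate. By (V1), different wells are disjoint.

The \emph{core} of $W$ is $W\cap\{V<V(z)+H/2\}$. Two atoms \emph{touch}, or are in \emph{contact}, if their distance is at most~$1$. A \emph{cluster} is a connected component for this relation, and a \emph{molecule} is a cluster whose shape lies in a core. Its \emph{species} is the class of its well under relabelling. We write $\cS$ for the finite set of species, $n_s$ for the number of atoms of species $s$, and $D_s=1/n_s$. The \emph{census} $\nn(x)\in\mathbb N^{\cS}$ of a configuration counts its molecules by species; $\ee_s$ is the census of one molecule of species $s$.

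\subsection{Scaling and rate constants}

The number of atoms will be of order $N$, and we observe them over times of order $L^2$. With $\varrho=NL^{-d}$ for the density, we let $L$ and $N$ depend on $\e$ in such a way that
\begin{equation}\label{eq:scaling}
2\e\log L\to H,\qquad L^{-\theta}\le\Lambda:=\varrho L^2\le L^\theta .
\end{equation}
The first condition matches the time of observation with the Kramers time $\rme^{H/\e}$. The number $\Lambda$ measures how many collisions a molecule has in this time. Bimolecular reactions without a barrier are seen when $\Lambda$ is of order one, and those with a barrier $H_0>0$ when $\Lambda$ is of order $\rme^{H_0/\e}$.

We define the rate constants by the equilibrium correlation functions of reaction-rate theory~\cite{Yam60,Cha78}. For $\gamma\in\mathbb N^{\cS}$, take a set of atoms in $\R^d$ with the total composition of $\gamma$. Let $\Omega_\gamma$ be the set of its shapes in which all clusters are molecules and the census is $\gamma$. Let $m$ be the measure $\rme^{-U}\d(x_2-x_1)\cdots\d(x_n-x_1)$, divided by the number of type-preserving permutations. For $\gamma\ne\gamma'$ with the same total composition set
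\begin{equation}\label{eq:J}
J(\gamma,\gamma')=\frac1\tau\int_{\Omega_\gamma}\P_x\bigl(x(\tau)\in\Omega_{\gamma'},\ \text{the path is connected}\bigr)\,m(\d x),
\qquad \tau=\rme^{(1-\omega)H/\e}.
\end{equation}
A path is \emph{connected} if the pairs of atoms that touch at some time in $[0,\tau]$ form a connected graph. The small number $\omega>0$ is fixed in~\eqref{eq:constants}. With $Z_s=m(\Omega_{\ee_s})$, $Z^\gamma=\prod_sZ_s^{\gamma_s}$ and $|\gamma|=\sum_s\gamma_s$, the rate constants are
\begin{equation}\label{eq:k}
\kk^\e_{\gamma\gamma'}=L^2\varrho^{|\gamma|-1}\,\frac{J(\gamma,\gamma')}{Z^\gamma},\qquad|\gamma|\in\{1,2\}.
\end{equation}
They are finite in number, and each involves at most $2q$ atoms. Their role is that of the cross-section in the Boltzmann equation. We assume that no reaction is infinitely fast on the chosen scale:
\begin{equation}\label{eq:K}
\limsup_{\e\to0}\ \kk^\e_{\gamma\gamma'}<\infty .
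\end{equation}

\subsection{Our main results}

The law of mass action for these constants is the system
\begin{equation}\label{eq:RD}
\partial_tc=D\Delta c+R(c),\qquad R(c)=\sum_{|\gamma|\in\{1,2\}}\sum_{\gamma'}\kk^\e_{\gamma\gamma'}\,c^\gamma\,(\gamma'-\gamma),\qquad c(0)=c^0,
\end{equation}
on the unit torus, where $c=(c_s)_{s\in\cS}$ and $D=\operatorname{diag}(D_s)$. For bounded $c^0\ge0$ it has a unique global solution $c^\e$ that is bounded on bounded time intervals (Lemma~\ref{lem:pde}).

We start~\eqref{eq:sde} with $\lfloor N\int c^0_s\rfloor$ molecules of each species $s$. Their centres of mass are independent, with densities proportional to $c^0_s(\cdot/L)$, and their shapes are arbitrary points of the cores. We observe the $\R^{\cS}$-valued measure
\[
\mu^\e(t)=\frac1N\sum_{\text{molecules $a$ at time }tL^2}\ee_a\,\delta_{X_a/L},
\]
where $X_a$ is the centre of mass of $a$, and $\ee_a=\ee_s$ if $a$ has species $s$. Let $\|\cdot\|_{\rm BL}$ be the norm dual to the bounded Lipschitz functions.

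\begin{theorem}[Law of mass action]\label{th:main}
For all $d\ge3$ and $q\ge2$ there are $n_*\in\mathbb N$ and $\theta,\omega,\beta>0$ with the following property. Assume {\rm(V1)}, {\rm(V2)}, \eqref{eq:scaling} and~\eqref{eq:K}. Then for every bounded $c^0\ge0$, every $T>0$ and all sufficiently small $\e$,
\[
\P\bigl(\|\mu^\e(T)-c^\e(T)\|_{\rm BL}>L^{-\beta}\bigr)\le L^{-\beta}.
\]
If $\kk^\e\to\kk$, then $\mu^\e(T)$ converges in probability to the solution at time $T$ of~\eqref{eq:RD} with constants~$\kk$.
\end{theorem}

Condition (V2) requires that chemical bonds saturate. The next statement shows that a repulsion between atoms of equal type achieves this, whatever the interaction between the different types. Let $\rho_0=\frac12(4n_*)^{-n_*}$. Let $w$ be a smooth, radial, radially nonincreasing function with $w=0$ for $|x|\ge1$ and $\Delta w<0$ for $|x|\le\frac12$.

\begin{proposition}[Saturation]\label{prop:sat}
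Let there be $q$ types. Let $V^0$ be an interaction of range $\rho_0$ that satisfies {\rm(V1)} and {\rm(V2)} for sets of atoms with pairwise different types. Then for $M$ large
\[
V=V^0+M\sum_{i<j\text{ of equal type}}w(x_i-x_j)
\]
satisfies {\rm(V1)} and {\rm(V2)}, with the same wells.
\end{proposition}

The simplest case has two types $\sA,\sB$ and a pair potential. Let $v$ be smooth and radial, with support in $\{r\le\rho_0\}$. Assume that $v$ is strictly decreasing on $[0,r_0]$, strictly increasing on $[r_0,r_1]$ and nonincreasing afterwards, with $v''(r_0)>0>v''(r_1)$ and $v(0)>v(r_1)$. The barriers for dissociation and association are $H=v(r_1)-v(r_0)$ and $H_0=v(r_1)>0$.

\begin{corollary}[Association and dissociation]\label{cor:dimer}
Let $V^0$ be the sum of $v(x_i-x_j)$ over pairs of different type, let $V$ be as in Proposition~\ref{prop:sat}, and let $V_1=0$. Assume $H_0<\theta H/2$, and take $L^2=\e\,\rme^{H/\e}$ and $\Lambda=\sqrt\e\,\rme^{H_0/\e}$. Then for every $T>0$, $\mu^\e(T)$ converges in probability to the solution at time $T$ of
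\[
\partial_tc_\sA-\Delta c_\sA=\partial_tc_\sB-\Delta c_\sB=-\bigl(\partial_tc_{\sA\sB}-\tfrac12\Delta c_{\sA\sB}\bigr)=\kk_-c_{\sA\sB}-\kk_+c_\sA c_\sB,
\]
where
\[
\kk_-=\frac1\pi\Bigl(\frac{r_1}{r_0}\Bigr)^{d-1}\sqrt{v''(r_0)\,|v''(r_1)|},\qquad
\kk_+=|\mathbb S^{d-1}|\,r_1^{d-1}\sqrt{\frac{2|v''(r_1)|}\pi}.
\]
\end{corollary}

Up to a geometric factor, $\kk_-$ is the rate constant of~\cite{PSV10,AMPSV12}, and $L^2$ is the time scale used there.

\subsection{The gradient structure of the limit}

The limit network may contain irreversible reactions, since some species may be much more stable than others. When all species can coexist at density $\varrho$, the reversibility of~\eqref{eq:sde} survives.

\begin{theorem}[Detailed balance]\label{th:db}
In the setting of Theorem~\ref{th:main}, let $\kk^\e\to\kk$. Suppose that one can assign to each type a positive weight, depending on $\e$, such that $\lambda_sZ_s/\varrho\to c^*_s\in(0,\infty)$ for all $s$, where $\lambda_s$ is the product of the weights of the atoms of $s$. Then $\kk_{\gamma\gamma'}=0$ for $|\gamma'|\ge3$, and
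\[
\kk_{\gamma\gamma'}(c^*)^\gamma=\kk_{\gamma'\gamma}(c^*)^{\gamma'}\qquad\text{for }|\gamma|,|\gamma'|\le2.
\]
\end{theorem}

In this case the limit system is a gradient flow of the relative entropy with respect to $c^*$, both for the structure of~\cite{Mie11} and for the cosh structure of~\cite{LMPR17,PS23}.

\subsection{Basic tools and main ideas}

\begin{itemize}
\item The forces inside a cluster sum to zero, so its centre of mass is a Brownian motion. Each atom therefore stays close to an isotropic martingale whose diffusivity lies in $[1/q,1]$, but is otherwise unknown.
\item Such martingales cannot concentrate much. An explicit supersolution shows that a ball of macroscopic radius $r$ holds a fraction $O(r^{d-2+\alpha})$ of the atoms, for some $\alpha>0$. This is a particle version of the duality method for reaction-diffusion systems~\cite{Pie10}. A gain over the critical exponent $d-2$ is also what underlies global regularity for quadratic systems~\cite{CGV19,Sou18,FMT20}.
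\item Because $\alpha>0$, collisions are rare during a short macroscopic time window, uniformly over the configurations that occur. Each atom then belongs to a bounded subsystem, which justifies the martingale approximation and closes the argument.
\item In each window we expand to second order in the number of molecules, conditionally on the present configuration. Expansions on successive time layers are familiar from kinetic theory~\cite{DHM24}. Here the a priori bound makes it unnecessary to carry correlations from one layer to the next.
\end{itemize}

\subsection{Structure of the paper}

Section~\ref{sec:scales} fixes the scales and constructs the supersolution. Section~\ref{sec:few} treats a bounded number of atoms, and Section~\ref{sec:sparse} proves the a priori bound. Sections~\ref{sec:cons} and~\ref{sec:stab} show that the empirical measure follows a consistent and stable scheme for~\eqref{eq:RD}, which gives Theorem~\ref{th:main}. The other results are proved in Section~\ref{sec:examples}. Section~\ref{sec:discussion} discusses the assumptions, and Section~\ref{sec:comparison} relates the result to earlier work.

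\begin{center}
\textbf{Summary of notation}\\[2mm]
\begin{small}
\begin{tabular}{lll}
$\varrho$, $\Lambda$ & density, collisions per molecule & \eqref{eq:scaling}\\
$\alpha$, $K$, $j_*$, $n_*$ & constants depending on $d$ and $q$ & \eqref{eq:constants}\\
$\ell$ & isolation distance & \eqref{eq:scales}\\
$\tau\ll\sigma_0\ll\sigma$ & microscopic times & \eqref{eq:scales}\\
$h_1\ll h_0\ll h$ & the same times in units of $L^2$ & \eqref{eq:scales}\\
$M_i$ & martingale that approximates atom $i$ & \eqref{eq:M}\\
$\zeta$ & time at which the a priori bounds fail & Section~\ref{sec:sparse}\\
$f_k$, $\cD_k$, $\xi_k$ & smoothed concentration, dissipation, residual & \eqref{eq:scheme}
\end{tabular}
\end{small}
\end{center}

\section{Scales and a supersolution}\label{sec:scales}

\subsection{Definitions}

We set
\begin{equation}\label{eq:constants}
\begin{gathered}
\alpha=\tfrac12(2q)^{-d/2},\quad\eta=\frac\alpha{20d},\quad\omega=\frac\eta8,\quad\kappa=\frac{\alpha\omega}{2(d+3)},\quad\beta=\frac{\alpha\kappa}{20},\\
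K=\Bigl\lceil\frac{4q(d+5)}\alpha\Bigr\rceil,\qquad j_*=\Bigl\lceil\frac{4(d+2)}{\alpha\kappa}\Bigr\rceil,\qquad n_*=K^{j_*}.
\end{gathered}
\end{equation}
Fix $T>0$, and define
\begin{equation}\label{eq:scales}
\ell=L^\eta,\quad h_1=\tau/L^2,\quad h_0=h_1^{1/(d+3)},\quad h\in[h_0^{\alpha/4},2h_0^{\alpha/4}],\quad\sigma_0=h_0L^2,\quad\sigma=hL^2,
\end{equation}
with $T/h$ an integer. Then $h=L^{-\kappa+o(1)}$, $\ell^{-1}=h_1^4L^{o(1)}$, and $h_0\le h_0^{\alpha/2}\le h^2$. The intervals $[t_k,t_{k+1}]$, with $t_k=k\sigma$, are called \emph{windows}.

We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le L^{C\theta}B$ for small $\e$, where the exponent $C$ depends \emph{only on $d$ and $q$}. This notation absorbs constants, powers of $\e$, and factors $\rme^{\theta H/\e}$. None of the numbers in~\eqref{eq:constants} depends on $\theta$. We choose $\theta$ last, so small that each of the finitely many factors $L^{C\theta}$ below is at most $h^{-\alpha/100}$. Other constants $C$ may depend on $V$, $V_1$, $T$, $c^0$ and the bound in~\eqref{eq:K}, but not on $\e$.

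An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-p})$ for every $p$, uniformly in the starting configuration. Such complements are discarded without further comment when we estimate quantities that are polynomially bounded in $L$.

The heat kernel of $\Delta$ on the torus of side $L$ is $p_t$. On the unit torus it is $p^1_t$, and $P_t=\rme^{tD\Delta}$.

\subsection{The supersolution}

The existence of an anomalous exponent as in the next lemma is known from Barenblatt's equation~\cite{KPV91}. We need only an explicit lower bound for it.

\begin{lemma}\label{lem:super}
For $0<r\le L$ and $\bar t=t+r^2$, let
\[
\psi_r(t,x)=C_d\,r^{d-2+2\alpha}\,\bar t^{-\alpha}\int_{\bar t/q}^{2\bar t}p_u(x)\,\d u .
\]
For a suitable $C_d$ we have $\psi_r(0,x)\ge1$ for $|x|\le3r$, $\int\psi_r(t,x)\,\d x\le2C_d\,r^{d-2+2\alpha}\bar t^{1-\alpha}$, and
\[
\partial_t\psi_r\ge a\Delta\psi_r\qquad\text{for all }a\in[1/q,1].
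\]
\end{lemma}

\begin{proof}
The first two claims follow from $p_u(x)\ge(4\pi u)^{-d/2}\rme^{-|x|^2/4u}$ and $\int p_u=1$. If $I$ denotes the integral, then
\[
\partial_tI-a\Delta I=(2-a)p_{2\bar t}+(a-1/q)p_{\bar t/q}\ge p_{2\bar t}.
\]
On the range of integration $p_u\le(2q)^{d/2}p_{2\bar t}$, so that $\alpha I/\bar t\le p_{2\bar t}$. This gives the third claim.
\end{proof}

We will also use an elementary fact, which follows by summing over dyadic shells. If a measure $\nu\ge0$ on the unit torus gives mass at most $Cr^{d-2+\alpha}$ to all balls of radius $r\ge\sqrt t$, where $t\le1$, then
\begin{equation}\label{eq:morrey}
\|p^1_{at}*\nu\|_\infty\le C't^{\alpha/2-1}\qquad\text{for }a\in[1/q,1].
\end{equation}
The following result is essentially known~\cite{FMT20}. We include the short proof, since Section~\ref{sec:sparse} is modelled on it.

\begin{lemma}\label{lem:pde}
System~\eqref{eq:RD} has a unique bounded solution on $[0,T]$. It is nonnegative, and its bound is independent of $\e$.
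\end{lemma}

\begin{proof}
Local existence, uniqueness and positivity are standard. Reactions conserve atoms, so $\bar c=\sum_sn_sc_s$ solves $\partial_t\bar c=\Delta(a\bar c)$ with $a(t,x)\in[1/q,1]$. Testing with the time reversal of $\psi_r$, for $L=1$, shows that $\bar c(t)$ gives mass at most $Cr^{d-2+\alpha}$ to balls of radius $r$. Let $M$ be the supremum of $|c|$ on a compact interval of existence. We have $|R(c)|\le C(1+M)\bar c$. Duhamel's formula on $[(t-u)_+,t]$ and~\eqref{eq:morrey} give $M\le Cu^{\alpha/2-1}+Cu^{\alpha/2}(1+M)$ for all $u\le1$. Choose $u$ small.
\end{proof}

\section{A bounded number of atoms}\label{sec:few}

In this section $n\le n_*$ atoms move in $\R^d$. Their centre of mass is a Brownian motion with generator $\Delta/n$. It is independent of the shape, which is a diffusion with generator $\Delta-\nabla U\cdot\nabla$ on the Euclidean space $\{\sum_ix_i=0\}$, reversible with respect to $m$. Both $|U|$ and $|\nabla U|$ are at most $C/\e$.

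For Brownian motion with a bounded drift, the transition density at time $1$ is at most $C\rme^{-|x-y|^2/C}$, with $C$ depending on the dimension and the bound~\cite{Aro68}. We apply this after rescaling space by $\e$ and time by $\e^2$. Since $|U(x)-U(y)|\le C|x-y|/\e$, the density $u_t$ with respect to $m$ of the shape process started at $x$ satisfies
\begin{equation}\label{eq:density}
\|u_t\|_\infty\lesssim\rme^{U(x)}
\end{equation}
at $t=\e^2$. By reversibility and the maximum principle, \eqref{eq:density} holds for all $t\ge\e^2$.

Around each bottom $z$ fix a small closed ball $O_z$ in the core, on which $V<V(z)+\theta H$.

\begin{lemma}[Relaxation]\label{lem:relax}
Let $n\ge2$ and $1\le r\le L$. From any starting point, w.o.p.\ the shape reaches $\bigcup_zO_z$ or has diameter at least $r$ within a time $\lesssim r^2$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be the complement of the target. We claim that
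\begin{equation}\label{eq:poincare}
\int F^2\,\d m\lesssim r^2\int|\nabla F|^2\,\d m\qquad\text{for }F\in C^\infty_c(\mathcal O).
\end{equation}
Let $\Gamma$ be the open set of shapes in which two groups of atoms, forming a partition, are separated by a gap larger than $1$ along some coordinate axis. Widening this gap leaves $U$ unchanged, and $F$ vanishes once the gap exceeds $r$. The one-dimensional Poincar\'e inequality, applied for each partition and each axis, bounds $\int_\Gamma F^2\,\d m$ as required.

The complement of $\Gamma$ is compact, and there we use the path argument of~\cite{HKS89}. For $x\notin\Gamma$, (V2) provides a polygonal path $y(t)$, $t\in[0,1]$, from $x$ to a bottom or to a point of $\Gamma$. For all $x'$ in a small ball around $0$ we have $V(y(t)+x')\le V(x+x')+2\theta H$ and
\begin{equation}\label{eq:path}
F(x+x')^2\le2F(y(1)+x')^2+C\int_0^1|\nabla F(y(t)+x')|^2\,\d t .
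\end{equation}
Multiply by $\rme^{-U(x+x')}\lesssim\rme^{-U(y(t)+x')}$ and integrate over $x'$. The first term on the right vanishes or has already been estimated. A finite covering gives~\eqref{eq:poincare}.

Let $\lambda$ be the lowest Dirichlet eigenvalue of $\mathcal O$, so that $1/\lambda\lesssim r^2$. By~\eqref{eq:density}, the probability of staying in $\mathcal O$ until time $\e^2+t$ is at most $\rme^{C/\e-\lambda t}$. Take $t=L^\theta/\lambda$.
\end{proof}

\begin{lemma}[Wells]\label{lem:well}
Let the shape start in the core of a well $W$. Let $T_W$ be its exit time from $W$, and let $\pi$ be the normalized restriction of $m$ to the core. Then
\begin{enumerate}
\item[(a)] $\P(T_W\le t)\lesssim L^{-1}+tL^{-2}$ for all $t$;
\item[(b)] $\|\P(x(t)\in\cdot\,,\,T_W>t)-\P(T_W>t)\,\pi\|_{\rm TV}\lesssim L^{-1/2}$ for all $t\ge2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $n\ge2$, and $t\le L^2$ in (a). During a time $\e^2$ the shape moves w.o.p.\ by less than any fixed constant. At the first multiple of $\e^2$ after $T_W$ it therefore lies in a neighbourhood of $\partial W$ on which $V\ge V(z)+(1-\theta)H$. Summing~\eqref{eq:density} over these times gives
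\[
\P_x(T_W\le t)\lesssim(1+t)\,L^{-2}\rme^{(V(x)-V(z))/\e}.
\]
Together with Lemma~\ref{lem:relax} for $r=1$, this shows that from the core the shape reaches $O_z$ before $T_W$ and within a time $\lesssim1$, except with probability $\lesssim L^{-1}$. Restarting in $O_z$ gives (a). By~\eqref{eq:density} it also gives
\begin{equation}\label{eq:incore}
\P(T_W>t,\ x(t)\notin\text{core})\lesssim L^{-1}\qquad\text{for }t\ge\ell .
\end{equation}

Now start in $O_z$ and let $t\in[L/2,L]$. By the spectral theorem and~\eqref{eq:density},
\[
\int|\nabla u_t|^2\,\d m\le t^{-1}\|u_{t/2}\|^2_{L^2(m)}\lesssim L^{-1}\rme^{U(z)}.
\]
From the closure of the core, the paths of (V2) stay in $W$ and so end at $z$. Let $\bar u$ be the Lebesgue average of $u_t$ over $O_z$. We apply~\eqref{eq:path} to $F=u_t-\bar u$ and use the Poincar\'e inequality on $O_z$, and find $\int_{\rm core}F^2\,\d m\lesssim L^{-1}\rme^{U(z)}$. As $m(\text{core})\lesssim\rme^{-U(z)}$, we get $\int_{\rm core}|F|\,\d m\lesssim L^{-1/2}$. By (a) and~\eqref{eq:incore}, the law at time $t$ is thus within $\tilde O(L^{-1/2})$ of $\pi$. The same follows at time $L$ for every starting point in the core. Part (b) results from~\eqref{eq:incore}, (a), and the Markov property at time $t-L$.
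\end{proof}

The next definitions apply to any number of atoms. A molecule is \emph{isolated} if its distance to all other atoms exceeds $\ell$. An atom is \emph{regular} if it belongs to an isolated molecule, and a configuration is regular if all its atoms are. Let $C_i(t)$ be the cluster of atom $i$ if this has at most $q$ atoms, and $C_i(t)=\{i\}$ otherwise. These sets form a partition. Define
\begin{equation}\label{eq:M}
M_i(t)=\sqrt2\int_0^t\frac1{|C_i|}\sum_{j\in C_i}\d B_j .
\end{equation}
The martingale $M_i$ has diffusivity $1/|C_i|\in[1/q,1]$. The covariation matrix of $M_i-M_j$ is a multiple of the identity, so this process is a time-changed Brownian motion. Hence
\begin{equation}\label{eq:hit}
\P\bigl(|y+M_i(t)-M_j(t)|\le r\text{ for some }t\bigr)\le(r/|y|)^{d-2},\qquad y\in\R^d,
\end{equation}
and the same holds conditionally for the increments after a stopping time.

\begin{lemma}[Martingale approximation]\label{lem:few}
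For $n\le n_*$ and any starting configuration,
\begin{enumerate}
\item[(a)] w.o.p.\ $\sup_{t\le L^2}|x_i(t)-x_i(0)-M_i(t)|\le L^{C_1\theta}$, with $C_1=C_1(d,q)$;
\item[(b)] for each $t\ge\ell^6$, $x(t)$ is regular except with probability $\lesssim\ell^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are proved by induction on $n$, the case $n=1$ being trivial.

(a) Let $r'\ge1$ be the bound for fewer than $n$ atoms, and let $r=L^\theta r'\lesssim1$. We divide the evolution into cycles. A cycle begins by waiting for the target of Lemma~\ref{lem:relax}. This takes a time $\lesssim1$, during which $x_i$ and $M_i$ move by $\lesssim1$.

If the shape is now in some $O_z$, the cycle ends when it leaves the well. Until then the atoms form one cluster of size at most $q$, whose centre has the increments of $M_i$. Thus $x_i-M_i$ moves by at most $2$.

Otherwise the atoms form two groups at distance at least $r/n$, and the cycle ends when the groups touch. Until then they evolve separately, and $x_i-M_i$ moves by at most $r'$. By~\eqref{eq:hit}, the probability of contact within time $L^2$ is $o(1)$.

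By this and Lemma~\ref{lem:well}(a), each cycle lasts at least $L^{2-C\theta}$ with conditional probability at least $1/2$. So w.o.p.\ there are $\lesssim1$ cycles before time $L^2$, and (a) follows.

(b) By the Markov property it suffices to treat $n\ell^5\le t\le\ell^6$. Apply Lemma~\ref{lem:relax} with $r=\ell^2$; the target is reached before time $\ell^5$. If the shape is then in some $O_z$, use Lemma~\ref{lem:well}(a) and~\eqref{eq:incore}. Otherwise there are two groups at distance at least $\ell^2/n$. By (a) and~\eqref{eq:hit} they come within distance $\ell$ with probability $\lesssim\ell^{-1}$, and the induction hypothesis applies to each of them.
\end{proof}

By (a), atoms move w.o.p.\ by $\lesssim\sqrt t$ in a time $t\in[1,L^2]$. Since $\sqrt\sigma=\sqrt h\,L$, the results of this section also hold on the torus, during one window, for systems of initial diameter $\lesssim\sqrt\sigma$.

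\section{Sparsity}\label{sec:sparse}

We return to the full system. A configuration is \emph{sparse} if each ball of radius $r\in[\ell^5,L]$ contains at most
\[
K+C_*N(r/L)^{d-2+\alpha}
\]
atoms. The constant $C_*$ is chosen below. For $r=\ell^5$ the second term is $O(L^{-\alpha/2})$, so such balls contain at most $K$ atoms. An \emph{$r$-component} is a connected component for the relation $|x_i-x_j|\le r$. In a sparse configuration the $\ell^4$-components have at most $K$ atoms.

For each window $[t_k,t_{k+1}]$ and each atom $i$ we define an \emph{exploration}. Let $u_0=t_k$, and let $S_0$ be the $\ell$-component of $i$ at this time. Let $u_{j+1}$ be the first time after $u_j$ in the window at which an atom of $S_j$ touches an atom outside $S_j$ (and $u_{j+1}=\infty$ if there is none). Let $S_{j+1}$ be the union of the $\ell$-components at time $u_{j+1}$ that meet $S_j$. Between $u_j$ and $u_{j+1}$ the set $S_j$ evolves as if there were no other atoms.

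Let $b_*=L^{(C_1+1)\theta}$. We define $\zeta$ as the first time at which
\begin{enumerate}
\item[(i)] the configuration is not sparse, or
\item[(ii)] some $x_i-M_i$ has moved by $b_*$ since the beginning of the current window, or
\item[(iii)] some exploration reaches $u_{j_*}$.
\end{enumerate}
If $u_j<\zeta$, then $|S_j|\le K^{j+1}\le n_*$. Before $\zeta$ and within a window, w.o.p.\ all atoms move by $\lesssim\sqrt t$ in any time $t\ge1$.

\begin{lemma}[Collisions are rare]\label{lem:rare}
Let $u$ be a stopping time, $1\le r\le r'\le\ell$, and $h'\in\{h_0,h\}$. Consider the atoms that are farther than $r'$ from atom $i$ at time $u$, and that come within distance $r$ of it in the same window, no later than $\zeta\wedge(u+h'L^2)$. On $\{u<\zeta\}$, their expected number given $\cF_u$ is
\[
\lesssim r^{d-2}\bigl(r'^{\,2-d}+h'^{\,\alpha/2}\bigr).
\]
\end{lemma}

\begin{proof}
During this time the increments of $x_i-x_j$ and $M_i-M_j$ differ by at most $4b_*$. Atoms and periodic images farther away than $\bar r=L^\theta\sqrt{h'}L$ can be discarded w.o.p. By~\eqref{eq:hit}, each remaining atom contributes at most $((r+4b_*)/|x_i-x_j|)^{d-2}$. By sparsity, summing over dyadic shells gives
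\[
\sum_{r'<|x_i-x_j|\le\bar r}|x_i-x_j|^{2-d}\le C\bigl(r'^{\,2-d}+\Lambda(\bar r/L)^\alpha\bigr).\qedhere
\]
\end{proof}

The same proof applies, with no need to stop at $\zeta$, to Brownian motions issued at time $u<\zeta$ from the centres of disjoint groups of atoms of diameter at most~$1$.

\begin{theorem}[A priori bounds]\label{th:sparse}
If $C_*$ is large enough, then $\P(\zeta\le TL^2)\le L^{-1}$ for small $\e$. At each time $t_k\le TL^2$, each atom is regular except with probability $\lesssim\ell^{-1}$.
\end{theorem}

\begin{proof}
\textbf{Step 1: The martingales are sparse.}
Let $\hat x_i(t)$ be the sum of $M_i(t)$ and the initial centre of the molecule containing $i$. Fix $t_*\le TL^2$, a point $y$ and a radius $1\le r\le L$. Put
\[
\lambda=(L/r)^\alpha,\qquad W_r=N(r/L)^{d-2+\alpha},\qquad\varphi(t,x)=\log\bigl(1+\lambda\psi_r(t_*-t,x-y)\bigr).
\]
By Lemma~\ref{lem:super}, $\partial_t\varphi+a(\Delta\varphi+|\nabla\varphi|^2)\le0$ for $a\in[1/q,1]$. Write $\varphi_i=\varphi(t,\hat x_i(t))$ and $\Phi=\exp(q^{-1}\sum_i\varphi_i)$. By It\^o's formula the drift of $\Phi$, divided by $\Phi$, is
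\[
\frac1q\sum_i\Bigl(\partial_t\varphi_i+\frac{\Delta\varphi_i}{|C_i|}\Bigr)+\frac1{q^2}\sum_{C}\frac1{|C|}\Bigl|\sum_{i\in C}\nabla\varphi_i\Bigr|^2
\le\frac1q\sum_i\Bigl(\partial_t\varphi_i+\frac{\Delta\varphi_i+|\nabla\varphi_i|^2}{|C_i|}\Bigr)\le0 .
\]
Here $C$ runs over the partition $\{C_i\}$, and we used the Cauchy--Schwarz inequality and $|C_i|\le q$. Since molecules have at most $q$ atoms, and their initial centres are independent with bounded densities,
\[
\E\,\Phi(t_*)\le\E\,\Phi(0)\le\exp\Bigl(C\lambda\varrho\int\psi_r(t_*,x)\,\d x\Bigr)\le\rme^{CW_r}.
\]
For $C_*$ large, Markov's inequality yields
\[
\P\bigl(\#\{i:|\hat x_i(t_*)-y|\le3r\}>K+C_*W_r\bigr)\le(1+\lambda)^{-K/q}\rme^{-W_r}\le L^{-d-5}.
\]
In the last inequality we used $\lambda\ge L^{\alpha/4}$ if $r\le L^{3/4}$, and $W_r\ge L^{1/2}$ otherwise. We take the union over integers $t_*$ and $r$ and over lattice points $y$. W.o.p.\ the $M_i$ move by $\lesssim1$ in unit time. Hence, except with probability $O(L^{-2})$, every configuration whose atoms are within distance $\ell$ of the $\hat x_i(t)$, for some $t\le TL^2+1$, is sparse.

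Up to time $\zeta\wedge TL^2$ we have $|x_i-\hat x_i|\le1+b_*T/h<\ell/2$. On the event just described, (i) therefore does not trigger $\zeta$.

\smallskip
\textbf{Step 2: Explorations stop.}
At time $u_j<\zeta$, the set $S_j$ has at most $n_*$ atoms and is farther than $\ell$ from all others. By Lemma~\ref{lem:rare}, the conditional probability that $u_{j+1}$ is finite and at most $\zeta$ is $\lesssim h^{\alpha/2}$, hence at most $h^{\alpha/4}$. So (iii) triggers $\zeta$ with probability at most $CNh^{-1}h^{\alpha j_*/4}\le L^{-2}$.

\smallskip
\textbf{Step 3: The martingale approximation persists.}
Up to time $\zeta$, a window consists, for atom $i$, of at most $j_*$ intervals. On each of them $i$ belongs to a system $S_j$ that evolves on its own, has at most $n_*$ atoms, and has diameter $\lesssim\sqrt\sigma$. Its clusters, and thus the increments of $M_i$, are those of the full system. By Lemma~\ref{lem:few}(a) and the strong Markov property, w.o.p.\ $x_i-M_i$ moves by at most $j_*L^{C_1\theta}<b_*$. So (ii) does not trigger $\zeta$, and the first claim is proved.

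\smallskip
\textbf{Step 4: Regularity.}
At time $0$ the probability in question is $O(\varrho\ell^d)$. For $k\ge1$, consider the $\ell^4$-component of $i$ at time $t_k-\ell^6$. If $\zeta>t_k$, it has at most $K$ atoms and w.o.p.\ stays farther than $\ell$ from all others until $t_k$, since atoms move by $\lesssim\ell^3$. Apply Lemma~\ref{lem:few}(b) to it.
\end{proof}

\section{Consistency}\label{sec:cons}

Let $\mu_k$ be the part of $\mu^\e(kh)$ that comes from isolated molecules, and let $\|\cdot\|_*$ be the norm dual to the H\"older space $C^\alpha$ of the unit torus. Define
\begin{equation}\label{eq:scheme}
f_k=P_{h_0}\mu_k,\qquad\cD_k=h+\int_0^h\|P_tf_k\|_2^2\,\d t,\qquad\xi_k=f_{k+1}-P_hf_k-\int_0^hR(P_tf_k)\,\d t .
\end{equation}
If $t_k<\zeta$, then sparsity and~\eqref{eq:morrey} give
\begin{equation}\label{eq:fbounds}
\|f_k\|_1\le C,\qquad\|P_tf_k\|_\infty\le Ct^{\alpha/2-1}\quad(0<t\le1),\qquad\cD_k\le Ch^{\alpha/2}.
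\end{equation}

\begin{theorem}[Consistency]\label{th:cons}
There are random variables $\iota_k\ge0$ with $\E\,\iota_k\lesssim\ell^{-1}$ such that
\[
\E\bigl[\|\xi_k\|_*\mathbf 1_{\zeta>t_{k+1}}\bigm|\cF_{t_k}\bigr]\lesssim h^{\alpha/4}\cD_k+\iota_k\qquad(0\le k<T/h).
\]
\end{theorem}

In the rest of this section we condition on $\cF_{t_k}$, assume $t_k<\zeta$, and shift time so that the window is $[0,\sigma]$. The letters $a,b$ denote molecules that are isolated at time $0$, regarded as sets of atoms.

For a set $I$ of atoms, $x^I$ is the solution of~\eqref{eq:sde} for these atoms alone, with the same initial positions and the same Brownian motions. It agrees with the true motion until $I$ touches its complement. Disjoint sets give independent processes. We write $x^{ab}$ for $x^{a\cup b}$. The centre $X_a(t)$ of $x^a$ is a Brownian motion with diffusivity $D_a$, independent of the shape of $x^a$.

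We call $a$ and $b$ \emph{close} when $|X_a-X_b|\le3$, and let $u_{ab}$ be the first time this happens. Put
\begin{gather*}
E_a=\{x^a\text{ leaves its well during }[0,\sigma]\},\qquad A_{ab}=\{\sigma_0\le u_{ab}\le\sigma\},\\
Y_a=\nn(x^a(\sigma))-\ee_a,\qquad Y_{ab}=\mathbf 1_{A_{ab}}\bigl(\nn(x^{ab}(\sigma))-\nn(x^a(\sigma))-\nn(x^b(\sigma))\bigr).
\end{gather*}

\subsection{One and two molecules}

Write $R(c)=\sum_s\rr_sc_s+\frac12\sum_{s,s'}\rr_{ss'}c_sc_{s'}$, with vectors $\rr_s$ and $\rr_{ss'}=\rr_{s's}$. We index these also by molecules, and we set
\[
g_{ab}=\int_{h_0}^hp^1_{(D_a+D_b)t}\Bigl(\frac{X_a(0)-X_b(0)}L\Bigr)\d t .
\]

\begin{lemma}\label{lem:two}
We have $\P(E_a\cup\{Y_a\ne0\})\lesssim h$, $\ N\,\P(A_{ab})\lesssim g_{ab}+h^2$, and
\[
\E\,Y_a=h\,\rr_a+\tilde O(h^2),\qquad N\,\E\,Y_{ab}=g_{ab}\,\rr_{ab}+\tilde O(hg_{ab}+h^2).
\]
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:well}. Below, $I_j=[j\tau,(j+1)\tau]$ runs over the intervals of this form that are contained in $[\sigma_0,\sigma]$. There are at most $1/h_1$ of them.

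\smallskip
\textbf{Step 1: One molecule.}
Let $Y^j=\nn(x^a((j+1)\tau))-\ee_a$ if $x^a$ has not left its well by time $j\tau$, is then in the core, and consists of molecules at time $(j+1)\tau$. Otherwise let $Y^j=0$. This can be nonzero only if the first exit occurs in $I_j$. By Lemma~\ref{lem:well} and~\eqref{eq:k},
\[
\E\,Y^j=(1+\tilde O(h))\,h_1\rr_a+\tilde O(L^{-1/2}),\qquad\text{so}\qquad\sum_j\E\,Y^j=h\,\rr_a+\tilde O(h^2).
\]
We have $Y_a=\sum_jY^j$, except in three cases. First, $x^a$ may be irregular at a multiple of $\tau$ or at $\sigma$; this has probability $\lesssim\ell^{-1}/h_1$ by Lemma~\ref{lem:few}(b). Second, the first exit may occur in $[0,\sigma]\setminus\bigcup_jI_j$, with probability $\lesssim h_0$. Third, after a first exit in $I_j$, the isolated molecules present at time $(j+1)\tau$ may touch or leave their wells before $\sigma$, with probability $\lesssim h(\ell^{-1}+h)$. All three probabilities are $\lesssim h^2$.

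\smallskip
\textbf{Step 2: Bounds on encounters.}
Let $y$ be a Brownian motion on the torus with diffusivity in $[1/q,2]$. Let $y'$ be an independent path that w.o.p.\ moves by $\lesssim1$ in unit time. Summing over integer times gives, for an interval $I\subset[\sigma_0/2,\sigma]$,
\begin{equation}\label{eq:sausage}
\P(|y-y'|\le3\text{ at some time in }I)\lesssim(1+|I|)\,\sigma_0^{-d/2}.
\end{equation}
Take $y=X_a-X_b$, and write $\bar p_t=p_{(D_a+D_b)t}$. For $t\ge\sigma_0/2$ we have $|\nabla\bar p_t|\lesssim\sigma_0^{-(d+1)/2}$ and $|\partial_t\bar p_t|\lesssim\sigma_0^{-d/2-1}$. Hence
\begin{equation}\label{eq:riemann}
\tau\sum_j\bar p_{j\tau}(y(0))=L^{2-d}\bigl(g_{ab}+\tilde O(h^2)\bigr).
\end{equation}
In the same way, summation over integer times shows that $\P(A_{ab})$ and $\sum_j\P(\text{close at some time in }I_j)$ are both $\lesssim L^{2-d}(g_{ab}+h^2)$.

\smallskip
\textbf{Step 3: Reduction to one interval.}
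Let $\gamma=\ee_a+\ee_b$. Start the two-molecule system at time $j\tau$ from $(x^a(j\tau),x^b(j\tau))$, and run it on $I_j$ with the same Brownian motions. We now let $Y^j$ be its final census minus $\gamma$, provided that neither $x^a$ nor $x^b$ has left its well by time $j\tau$, the starting shape is in $\Omega_\gamma$, the path is connected, and the final configuration consists of molecules. Otherwise $Y^j=0$.

Call a quantity \emph{small} if it is $\lesssim L^{2-d}(hg_{ab}+h^2)$. We claim that $\E|Y_{ab}-\sum_jY^j|$ is small. We first remove three events.

(1) One of $x^a,x^b$ leaves its well, or is outside the core at $\sigma$ or at an endpoint of some $I_j$. This has probability $\lesssim h$ and is independent of the centres. By Step~2, its contribution is small for $Y_{ab}$ and for those $Y^j$ for which $a,b$ are close in $I_j$. Any other $Y^j$ can be nonzero only if the first exit is in $I_j$ and $x^a$ touches $x^b$ in $I_j$. Given the shape processes, \eqref{eq:sausage} bounds the probability of this by $\tilde O(\tau\sigma_0^{-d/2})$, which is small.

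(2) The molecules are close at a time in $[\sigma_0,\sigma]$ that is within $\ell^6$ of a multiple of $\tau$, or at least $\ell^6$ after $u_{ab}$. This has probability $\lesssim L^{2-d}h_0^{-d/2}\ell^{-1}$. For the first alternative this follows from~\eqref{eq:sausage}. For the second, if $u_{ab}<\sigma_0/2$, combine $\P(u_{ab}<\sigma_0/2)\lesssim\ell^{-1}$ with~\eqref{eq:sausage} for the later visit. If $u_{ab}\ge\sigma_0/2$, combine~\eqref{eq:sausage} with the bound $\tilde O(\sum_{n\ge\ell^6}n^{-d/2})$ on the probability of a return. The bound remains small after multiplication by the number of intervals.

(3) The molecules are close at a time in $[\sigma_0,\sigma]\setminus\bigcup_jI_j$. This has small probability by~\eqref{eq:sausage}, and outside (1) and (2) all $Y^j$ then vanish.

Outside these events, either $Y_{ab}$ and all $Y^j$ vanish, or all close times lie in one $I_j$ and $u_{ab}\le(j+1)\tau-\ell^6$. In the latter case $x^{ab}$ coincides on $I_j$ with the restarted system. Apply Lemma~\ref{lem:few}(b) at time $u_{ab}$, and then Lemma~\ref{lem:well}(a) and~\eqref{eq:hit} at time $(j+1)\tau$. Except on an event of probability $\lesssim h\,\P(A_{ab})$, the system $x^{ab}$ is regular at $(j+1)\tau$ and at $\sigma$, and in between its molecules neither touch nor leave their wells. Then $Y_{ab}=Y^j$; if the path on $I_j$ is not connected, both vanish. This proves the claim.

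\smallskip
\textbf{Step 4: The rate constant.}
For two molecules with given shapes in their cores and relative centre $y'$, let $Q(y')$ be the expectation of the outcome defined in Step~3. It can be nonzero only through contact between the two separate evolutions. For fixed Brownian motions, the set of $y'$ that lead to contact has volume at most
\begin{equation}\label{eq:Theta}
\Theta=C\sum_{0\le n\le\tau}\Bigl(\e^{-1}+\max_i\operatorname*{osc}_{[n,n+1]}B_i\Bigr)^d,
\end{equation}
and w.o.p.\ it lies in $\{|y'|\lesssim\sqrt\tau\}$. So $\int|Q|\,\d y'\lesssim\tau$ and $\int|y'||Q|\,\d y'\lesssim\tau^{3/2}$, uniformly in the shapes, and the torus may be replaced by $\R^d$.

For integrands that are invariant under relabelling, $m$ on $\Omega_\gamma$ equals $Z^\gamma\,\pi_a\otimes\pi_b\otimes\d y'$, with an extra factor $\frac12$ if the two species agree. In that case $\rr_{ab}$ carries a factor~$2$. Hence \eqref{eq:J} and~\eqref{eq:k} say that
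\[
\int Q\,\d\pi_a\,\d\pi_b\,\d y'=\tau\,\rr_{ab}/\Lambda .
\]
At time $j\tau$ the relative centre has density $\bar p_{j\tau}(\cdot-y(0))$. It is independent of the shapes, whose law on the event of no exit is within $\tilde O(h)$ of $\pi_a\otimes\pi_b$ by Lemma~\ref{lem:well}. Therefore
\[
\E\,Y^j=\tau\,\bar p_{j\tau}(y(0))\bigl(\rr_{ab}/\Lambda+\tilde O(h)\bigr)+\tilde O\bigl(\tau^{3/2}\sigma_0^{-(d+1)/2}\bigr).
\]
The last terms sum to $\tilde O(L^{2-d}hh_0)$. We conclude with~\eqref{eq:riemann} and $NL^{2-d}=\Lambda$.
\end{proof}

\subsection{All molecules}

\begin{proof}[Proof of Theorem~\ref{th:cons}]
We drop the index $k$. Let $\iota$ be the sum of $\P(\zeta\le\sigma)$ and $N^{-1}$ times the expected numbers of irregular atoms at times $0$ and $\sigma$. Its unconditional expectation is $\lesssim\ell^{-1}$ by Theorem~\ref{th:sparse}. We compare $\mu_{k+1}$ with
\[
\tilde\mu=\frac1N\sum_a\Bigl[\ee_a\,\delta_{X_a(\sigma)/L}+\Bigl(Y_a+\frac12\sum_{b\ne a}Y_{ab}\Bigr)\delta_{X_a(0)/L}\Bigr].
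\]

\smallskip
\textbf{\boldmath Step 1: Mean and variance of $\tilde\mu$.}
By the semigroup property, $N^{-2}\sum_{a,b}g_{ab}\le C\cD$. The diagonal terms contribute only $O(N^{-1}h_0^{-d/2})$. By Lemma~\ref{lem:two},
\begin{equation}\label{eq:count}
\sum_a\P(E_a\cup\{Y_a\ne0\})+\sum_{a\ne b}\P(A_{ab})\lesssim N\cD,
\end{equation}
and up to $\tilde O(h\cD)$ in total variation
\[
\E\,\tilde\mu=P_h\mu+\frac hN\sum_a\rr_a\,\delta_{X_a(0)/L}+\frac1{2N^2}\sum_{a,b}\rr_{ab}\,g_{ab}\,\delta_{X_a(0)/L}.
\]
Expanding $\int_{h_0}^hR(P_t\mu)\,\d t$ gives the same two sums, up to $O(h_0)$, with each Dirac mass spread out by heat kernels over a distance $\lesssim\sqrt h$. This costs $\tilde O(h^{\alpha/2}\cD)$ in $\|\cdot\|_*$. Extending the integral to $[h_0,h+h_0]$ costs $O(h_0/h)\le h^2$, and applying $P_{h_0}$ to it costs $O(h_0^{\alpha/2}\cD)$.

Terms of $\tilde\mu$ with disjoint indices are independent. For distinct $a,b,b'$, conditioning on $X_a$ and using~\eqref{eq:sausage} shows that $\P(A_{ab}\cap A_{ab'})$ and $\P(A_{ab})\P(A_{ab'})$ are $\lesssim N^{-2}h_0^{-d}$. Hence $\operatorname{Var}\langle\tilde\mu,\phi\rangle\lesssim N^{-1}h_0^{-d}\|\phi\|_\infty^2$, and so $\E\|P_{h_0}(\tilde\mu-\E\tilde\mu)\|_1\lesssim N^{-1/2}h_0^{-d}\le h^2$. Altogether,
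\[
\E\Bigl\|P_{h_0}\tilde\mu-P_hf-\int_0^hR(P_tf)\,\d t\Bigr\|_*\lesssim h^{\alpha/2}\cD .
\]
Since $P_{h_0}$ is a contraction for $\|\cdot\|_*$, it remains to estimate $\|\mu_{k+1}-\tilde\mu\|_*$ on $\{\zeta>\sigma\}$.

\smallskip
\textbf{Step 2: Contacts do not proliferate.}
Let $v_a$ and $v_{ab}$ be the first times at which, in the true dynamics, $a$ and $a\cup b$ touch their complements. An atom is \emph{exceptional} if it is irregular at time $0$, or lies in a molecule $a$ with $u_{ab}<\sigma_0$ for some $b$. By Lemma~\ref{lem:rare} with $h'=h_0$, the number $N_0$ of exceptional atoms satisfies $\E N_0\lesssim N(\iota+h^2)$. An atom is a \emph{root} if it is exceptional, or lies in a molecule $a$ for which $E_a$ or some $A_{ab}$ occurs.

\emph{Let $\mathcal C$ be a set of atoms that does not touch its complement during the window. Then the number of $a\subset\mathcal C$ with $v_a\le\sigma$ and $v_a<\zeta$ is at most $n_*$ times the number of roots in $\mathcal C$.}

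We show that each such $a$ is contained in a set $S_j$, with $u_j\le v_a$, of the exploration of some root in $\mathcal C$. This suffices, because the sets of one exploration are nested and have at most $n_*$ atoms. The statement is clear if $a$ consists of roots. We treat the other molecules in increasing order of $v_a$. Such a molecule has diameter less than $1$ up to time $v_a$, when it touches an atom $i\in\mathcal C$.

If $i$ lay in a molecule $b$ without roots and with $v_b=v_a$, then $a$ and $b$ would be close at that time, and would consist of roots. So $i$ is a root, or lies in a molecule treated earlier. In both cases $i\in S_j$ in the exploration of some root in $\mathcal C$, with $u_j<v_a$. Take the largest such $j$. If $a$ meets $S_j$, then $a\subset S_j$, since $S_j$ is a union of $\ell$-components at time $u_j$. Otherwise $u_{j+1}=v_a$ and $a\subset S_{j+1}$. This proves the statement.

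Taking for $\mathcal C$ the set of all atoms and using~\eqref{eq:count}, we obtain
\begin{equation}\label{eq:touched}
\E\,\#\{a:v_a\le\sigma,\ v_a<\zeta\}\lesssim N(\cD+\iota).
\end{equation}

\smallskip
\textbf{Step 3: Pathwise comparison.}
Assume $\zeta>\sigma$, and let
\[
N_1=\#\{a:E_a\text{ occurs and }v_a\le\sigma\},\qquad N_2=\#\{\{a,b\}:A_{ab}\text{ occurs and }v_{ab}\le\sigma\}.
\]
Consider the components of the graph of pairs of atoms that touch during the window. Call a component \emph{simple} if it is a single molecule $a$, or a union $a\cup b$ for which $A_{ab}$ occurs. A root in any other component is exceptional, or belongs to a molecule or pair counted in $N_1$ or $N_2$. By Step~2, the non-simple components contain at most $C(N_0+N_1+N_2)$ atoms.

A simple component follows $x^a$ or $x^{ab}$. Its final census is therefore $\ee_a+Y_a$ or $\ee_a+\ee_b+Y_a+Y_b+Y_{ab}$. If $Y_{ab}\ne0$ and $a\cup b$ is not a simple component, then the pair is counted in $N_2$. The positions in $\tilde\mu$ and $\mu_{k+1}$ that belong to one simple component differ by $\lesssim\sqrt h$, and they agree for a single molecule with no exit and $Y_a=0$. With~\eqref{eq:count} we find
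\[
\E\bigl[\|\mu_{k+1}-\tilde\mu\|_*;\ \zeta>\sigma\bigr]\lesssim h^{\alpha/2}\cD+\iota+N^{-1}\,\E[N_1+N_2;\ \zeta>\sigma].
\]

\smallskip
\textbf{\boldmath Step 4: Estimate of $N_1$.}
Define $r$ by $r^{d-2}=h^{-\alpha/4}$. Let $F_a$ be the event that, during the window, $X_a$ comes within distance $r$ of an atom of $x^{a^c}$, the system with $a$ removed. This event is independent of $E_a$. On $F_a\setminus E_a$ the true dynamics agrees with $(x^a,x^{a^c})$ up to the time of this approach. Lemma~\ref{lem:rare} therefore gives
\[
\P(F_a)\,\P(E_a^c)\lesssim r^{d-2}h^{\alpha/2}+\iota,\qquad\text{and hence}\qquad\P(E_a\cap F_a)\lesssim h(h^{\alpha/4}+\iota).
\]
On $E_a\setminus F_a$, at the exit time, $a$ is farther than $r-1$ from all other atoms in the true dynamics. By Lemma~\ref{lem:rare}, applied at this time, a later contact before $\zeta$ has conditional probability $\lesssim h^{\alpha/4}$. Thus $\E[N_1;\zeta>\sigma]\lesssim Nh(h^{\alpha/4}+\iota)$.

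\smallskip
\textbf{\boldmath Step 5: Estimate of $N_2$.}
By the independence of shapes and centres, the pairs for which $E_a$ or $E_b$ occurs contribute $\lesssim h\sum\P(A_{ab})\lesssim Nh\cD$. For the other pairs, write $u=u_{ab}$ and $v=v_{ab}$. Up to time $u\wedge v$ the true dynamics is $(x^a,x^b,x^{(a\cup b)^c})$. There are three cases.

\emph{Case 1: $u\le v$, and at time $u$ no other atom is within $\ell$ of $a\cup b$.} Lemma~\ref{lem:rare} at time $u$ bounds the contribution by $\tilde O(h^{\alpha/2}\sum\P(A_{ab}))\lesssim Nh^{\alpha/2}\cD$.

\emph{Case 2: $v<\sigma_0$, or $v<u$ and $|X_a(v)-X_b(v)|>\ell$.} After exchanging $a$ and $b$ if necessary, $v=v_a\le v_b$. Fix $a$ and condition on $\cF_{v_a}$, with $v_a<\zeta$. Consider the molecules $b$ that have had no earlier contact and no exit; for these, $X_b$ is the true centre. At most $K$ of them are within $\ell$ of $X_a$. By Lemma~\ref{lem:rare}, the expected number of the others that later become close to $a$ is $\lesssim h^{\alpha/2}$. The contribution is thus
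\[
\lesssim\E\,\#\{a:v_a<\sigma_0\wedge\zeta\}+h^{\alpha/2}\,\E\,\#\{a:v_a\le\sigma,\ v_a<\zeta\}\lesssim Nh^2+Nh^{\alpha/2}(\cD+\iota),
\]
by Lemma~\ref{lem:rare} with $h'=h_0$ and by~\eqref{eq:touched}.

\emph{Case 3: all other pairs.} At time $u\wedge v\in[\sigma_0,\sigma]$, both $X_a$ and $X_b$ are within $\ell+5$ of one atom of $x^{(a\cup b)^c}$. W.o.p.\ they are within $2\ell$ of it at the preceding integer time. The three processes are independent. Summing over this time, this atom and the pair gives a contribution
\[
\lesssim\sigma N^3\bigl(\ell^d\sigma_0^{-d/2}\bigr)^2\lesssim NL^{-2}\ell^{2d}h_0^{-d}\le Nh^2 .
\]
Since $\cD\ge h$, the theorem follows.
\end{proof}

\section{Stability and passage to the limit}\label{sec:stab}

We compare $f_k$ with $c_k=c^\e(kh)$ in a negative Sobolev norm, as in the modulated-energy method~\cite{Ser20}. Let
\[
G=(1-D\Delta)^{-1}=\int_0^\infty\rme^{-t}P_t\,\d t,\qquad\|e\|_-^2=\langle e,Ge\rangle .
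\]
The following statement is deterministic.

\begin{lemma}[Stability]\label{lem:stab}
Let $f_0,\dots,f_n\ge0$, with $nh\le T$, satisfy~\eqref{eq:fbounds}. Define $\cD_k$ and $\xi_k$ by~\eqref{eq:scheme}, and let
\[
\delta=\|f_0-c^0\|_-^2+\sum_{k<n}\|\xi_k\|_*+h^{\alpha/2}.
\]
There are $\delta_0,C>0$, independent of $\e$, such that $\delta\le\delta_0$ implies $\|f_n-c_n\|_-^2\le C\delta$ and $\sum_{k<n}\cD_k\le C$.
\end{lemma}

\begin{proof}
Since $c^\e$ is bounded, Duhamel's formula shows that $(c_k)$ satisfies the scheme in~\eqref{eq:scheme} with residuals $O(h^{1+\alpha/2})$ in $\|\cdot\|_*$. So $e_k=f_k-c_k$ satisfies
\[
e_{k+1}=P_he_k+\rho_k+\xi_k',\qquad|\rho_k|\le C\int_0^h\bigl(|P_te_k|+|P_te_k|^2\bigr)\d t,\qquad\sum_{k<n}\|\xi'_k\|_*\le C\delta .
\]
By~\eqref{eq:fbounds} we also have $\|\nabla P_te_k\|_\infty\le Ct^{(\alpha-3)/2}$ for $t\le1$. Splitting the integral that defines $G$ at $t=|x-y|^2$ gives $\|Ge_k\|_{C^\alpha}\le C$. Since $\|Ge\|_2\le\|e\|_-$, it follows that $\|Ge_k\|_\infty$ is small whenever $\|e_k\|_-$ is small.

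Let $d_k=\int_0^h\|P_te_k\|_2^2\,\d t\le Ch^{\alpha/2}$. From $\frac{\d}{\d t}\|P_te\|_-^2=2\|P_te\|_-^2-2\|P_te\|_2^2$ we obtain $\|P_he_k\|_-^2+2d_k\le(1+2h)\|e_k\|_-^2$. By convexity,
\begin{align*}
\|e_{k+1}\|_-^2+2d_k&\le(1+2h)\|e_k\|_-^2+2\langle\rho_k+\xi_k',Ge_{k+1}\rangle\\
&\le(1+2h)\|e_k\|_-^2+C\sqrt{hd_k}\,\|e_{k+1}\|_-+Cd_k\|Ge_{k+1}\|_\infty+C\|\xi'_k\|_* .
\end{align*}
In particular $\|e_{k+1}\|_-^2\le2\|e_k\|_-^2+C\delta$. If $\|e_k\|_-$ and $\delta$ are below a fixed threshold, then the term $Cd_k\|Ge_{k+1}\|_\infty$ is at most $d_k/2$, and
\[
\|e_{k+1}\|_-^2+d_k\le(1+Ch)\|e_k\|_-^2+C\|\xi_k'\|_* .
\]
For $\delta_0$ small, induction and Gronwall's lemma show that the threshold is never reached, and that $\|e_n\|_-^2+\sum_{k<n}d_k\le C\delta$. Finally, $\cD_k\le Ch+2d_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $k_*$ be the first $k$ with $\sum_{j\le k}\cD_j>L^\theta$, or $T/h$ if this is smaller. Then $\{k<k_*\}\in\cF_{t_k}$, and Theorem~\ref{th:cons} gives
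\[
\E\sum_{k<k_*}\|\xi_k\|_*\mathbf 1_{\zeta>t_{k+1}}\lesssim h^{\alpha/4}+\ell^{-1}h^{-1}\lesssim h^{\alpha/4}.
\]
The initial error comes from sampling, from the molecules that are not isolated, and from smoothing:
\[
\E\|f_0-c^0\|_-\lesssim(N^{-1/2}+\ell^{-1})h_0^{-d/4}+h_0^{1/2}\lesssim h .
\]
By Markov's inequality and Theorem~\ref{th:sparse}, except with probability $\lesssim h^{\alpha/8}$, we have $\zeta>TL^2$ and Lemma~\ref{lem:stab} applies with $n=k_*$ and $\delta\le h^{\alpha/8}$. Then $\sum_{j\le k_*}\cD_j\le C$, which forces $k_*=T/h$. Hence $\|f_{T/h}-c^\e(T)\|_-\le Ch^{\alpha/16}$.

The norm $\|\cdot\|_-$ controls $\|\cdot\|_{\rm BL}$. Removing $P_{h_0}$ costs $O(h_0^{1/2})$. The molecules that are not isolated have total mass at most $h$, except with probability $\lesssim\ell^{-1}/h$. This proves the estimate with $\beta=\alpha\kappa/20$.

If $\kk^\e\to\kk$, the uniform bound of Lemma~\ref{lem:pde} and Gronwall's lemma show that $c^\e$ converges uniformly to the solution with constants $\kk$.
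\end{proof}

\section{Detailed balance and examples}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{th:db}]
Connectedness of a path is invariant under time reversal, so $J(\gamma,\gamma')=J(\gamma',\gamma)$. Let $c^{*,\e}_s=\lambda_sZ_s/\varrho$. Then
\[
\kk^\e_{\gamma\gamma'}(c^{*,\e})^\gamma=L^2\varrho^{-1}\lambda^\gamma J(\gamma,\gamma').
\]
This is symmetric, because $\gamma$ and $\gamma'$ consist of the same atoms and so $\lambda^\gamma=\lambda^{\gamma'}$.

A connected path that starts in $\Omega_{\gamma'}$ arises from $|\gamma'|-1$ successive mergers of subsystems, each of which evolves on its own until its merger. Fix the Brownian motions, the initial shapes of the molecules, and the tree of mergers. Integrate over the relative translation of the last two subsystems, and continue down the tree. Each integration contributes at most the factor $\Theta$ of~\eqref{eq:Theta}, which does not depend on the initial positions. Hence $J(\gamma',\gamma)\lesssim\tau^{|\gamma'|-2}Z^{\gamma'}$, and
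\begin{equation}\label{eq:three}
\kk^\e_{\gamma\gamma'}\lesssim L^2\varrho^{|\gamma'|-1}\tau^{|\gamma'|-2}=\Lambda(\Lambda h_1)^{|\gamma'|-2}.
\end{equation}
For $|\gamma'|\ge3$ it follows that $\kk^\e_{\gamma\gamma'}\to0$. This argument does not use~\eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sat}]
For atoms of pairwise different types we have $V=V^0$. Consider then $n\le n_*$ atoms, two of which have the same type. It suffices to show that every component of every set $\{V<\text{const}\}$ is unbounded. Suppose that one is bounded. It then contains a local minimum $x$ of $V$.

Let $l_k=(4n)^k\rho_0$. The partition of $x$ into $l_k$-components changes at most $n-1$ times as $k$ grows. So for some $k<n$ it is the same for $l_k$ and $l_{k+1}$. Its groups have diameter at most $nl_k\le\frac12$, and mutual distances larger than $4nl_k$.

Suppose that there are at least two groups. Let $\bar x_i$ be the centre of the group of $i$, and move each atom along $x_i+t\bar x_i$, $t\ge0$. The groups move rigidly. For $i,j$ in different groups we have $(x_i-x_j)\cdot(\bar x_i-\bar x_j)>0$, so their distance increases to infinity. Along this path $V^0$ is constant and the repulsion does not increase. This contradicts boundedness.

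So there is one group, of diameter at most $\frac12$. For an atom $i$ that has a partner of the same type, $\Delta_iV(x)\le C-M/C<0$ if $M$ is large. This is impossible at a local minimum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimer}]
The shape of a pair $\sA\sB$ is the difference $y\in\R^d$ of its positions, with generator $\mathcal L=2\rme^{v/\e}\operatorname{div}(\rme^{-v/\e}\nabla\,\cdot\,)$. The only well is the component of $\{v<H_0\}$ that contains the sphere $|y|=r_0$. Conditions (V1) and (V2) for the pair are clear, so Proposition~\ref{prop:sat} applies, and~\eqref{eq:scaling} holds. We have $Z_\sA=Z_\sB=1$, and by Laplace's method
\[
Z_{\sA\sB}\sim|\mathbb S^{d-1}|\,r_0^{d-1}\sqrt{2\pi\e/v''(r_0)}\;\rme^{(H-H_0)/\e}.
\]
Thus $\varrho Z_{\sA\sB}$ has a positive limit, and~\eqref{eq:three} holds, with the weight $\varrho$ for both types. The only reactions with $|\gamma|,|\gamma'|\le2$ are $\sA+\sB\rightleftharpoons\sA\sB$. It remains to compute $J=J(\ee_{\sA\sB},\ee_\sA+\ee_\sB)$.

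Following Debye~\cite{Deb42}, set
\[
I(r)=\int_{r_0}^{r\vee r_0}\rme^{v(u)/\e}u^{1-d}\,\d u,\qquad\chi(y)=\frac{I(|y|)}{I(\infty)},\qquad\mathrm{cap}=\frac{2|\mathbb S^{d-1}|}{I(\infty)} .
\]
The measure $(\mathcal L\chi)\,m$ is uniform on the sphere $|y|=r_0$, with total mass $\mathrm{cap}$. By reversibility and Lemma~\ref{lem:well},
\[
\int_{\rm core}\bigl(\E_y\chi(y(\tau))-\chi(y)\bigr)\,m(\d y)=\mathrm{cap}\int_0^\tau\P_{r_0}(y(t)\in\text{core})\,\d t\sim\tau\,\mathrm{cap}.
\]
We have $\chi\lesssim L^{-1}$ on the core, and $1-\chi\lesssim\ell^{-1}$ for $|y|>\ell$. By Lemma~\ref{lem:few}(b), the left-hand side equals $\tau J+\tilde O(Z_{\sA\sB}/\ell)$. Laplace's method gives
\[
\mathrm{cap}\sim2|\mathbb S^{d-1}|\,r_1^{d-1}\sqrt{|v''(r_1)|/(2\pi\e)}\;\rme^{-H_0/\e}.
\]
So $\tau\,\mathrm{cap}/Z_{\sA\sB}$ is of order $h_1$, the error term is negligible, and $J\sim\mathrm{cap}$. We conclude that $L^2J/Z_{\sA\sB}\to\kk_-$ and $\Lambda J\to\kk_+$. In particular~\eqref{eq:K} holds, and Theorem~\ref{th:main} applies.
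\end{proof}

\section{Discussion}\label{sec:discussion}

\emph{The range of the scaling.}
Condition~\eqref{eq:scaling} allows both activation energies to be infinitely large compared with the temperature. A molecule then has a diverging number of collisions for each reaction. However, the bimolecular barrier must be a small fraction of $H$, and our value of $\theta$ is far from optimal. Some restriction is to be expected for general potentials. The number of ternary collisions per molecule is formally $\Lambda\varrho=\Lambda^2/L^2$, so for $\Lambda\ge L$ a third body could affect the kinetics. We do not treat the range $L^\theta<\Lambda<L$.

\medskip
\emph{Assumptions on the potential.}
The landscape enters the proof of Theorem~\ref{th:main} only through Lemmas~\ref{lem:well} and~\ref{lem:few}. No information is needed on how reactions proceed, so isomerization, dissociation, association and exchange are treated together. Apart from smoothness and finite range, nothing is assumed about more than $n_*$ atoms, not even thermodynamic stability. Theorem~\ref{th:sparse} shows that larger aggregates do not form on the time scale considered.

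\medskip
\emph{Gradient flows.}
We have shown that solutions of a Wasserstein gradient flow converge to solutions of a mass-action system, which under detailed balance is again a gradient flow. We have not proved Gamma-convergence of the action functionals, as~\cite{AMPSV12} does for one particle. That statement concerns evolutions of exponentially small probability, for which sparsity may fail. The results of~\cite{LMPR17,PS23} suggest that the limit should have the cosh form.

\section{Comparison with earlier derivations of reaction kinetics}\label{sec:comparison}

Work on Kramers' limit has mostly concerned a fixed number of degrees of freedom. This includes the variational results~\cite{PSV10,HN11,AMPSV12,LMPR17,PS23}, the approach of Evans and Tabrizian~\cite{ET16}, and sharp asymptotics for transition times~\cite{BEGK04}. The reaction is derived there, and the limit is linear. Funaki~\cite{Fun04} studied a zero-temperature limit for many Brownian particles with a pair potential. He obtained the motion of a crystal, and the coagulation of chains in one dimension, rather than an equation for concentrations.

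Nonlinear equations have been derived from particles with prescribed reaction rules. Oelschl\"ager~\cite{Oel89} treated moderate interaction. Mean-field limits were proved by Lim, Lu and Nolen~\cite{LLN20} and by Isaacson, Ma and Spiliopoulos~\cite{IMS22}, and recently with inertia in~\cite{ILS26}. Closest to our scaling are the kinetic limits, with $\Lambda$ fixed, of Lang and Nguyen~\cite{LN80} and Hammond and Rezakhanlou~\cite{HR07} for coagulation, and of Sznitman~\cite{Szn87} for annihilation. There too the macroscopic rate is found from a two-body problem. The results on coagulation allow infinitely many species, which ours does not.

Theorem~\ref{th:main} takes the limit of large activation energy and the limit of many particles at the same time. To our knowledge it is the first derivation of nonlinear mass-action reaction-diffusion systems from a dynamics that consists only of Brownian motion and potential forces.

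\end{document}
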